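\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\pd{\partial}
\def\db{\bar\partial}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\la{\lambda}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title[Uniform asymptotics of the Bergman kernel]{Uniform asymptotics of the Bergman kernel on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that H\"ormander's boundary formula for the Bergman kernel holds uniformly, with remainder $O(\delta^{1/2})$, on every bounded pseudoconvex domain with $C^4$ boundary. For smooth boundaries, Fefferman's expansion holds uniformly in powers of $\delta/\la^2$. Here $\delta$ is the distance to the boundary and $\la$ is the least Levi eigenvalue. No finite type condition is assumed, and the exponents are optimal. We also find the sharp uniform remainder in Tian's formula for semipositive metrics on ample line bundles.
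\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary behavior, in all dimensions, of the Bergman kernel
\[
K(z)=\sup\big\{|f(z)|^2:\ f\text{ holomorphic in }\Omega,\ \|f\|_{L^2(\Omega)}\le1\big\}
\]
of a bounded pseudoconvex domain $\Omega\subset\C^{n+1}$, $n\ge1$. Let $\rho$ be the signed distance to $\pd\Omega$, negative in $\Omega$. For $z\in\Omega$ near the boundary, put $\delta=-\rho(z)$ and let $p$ be the nearest boundary point. The Levi form $\mathcal L_p$ is the restriction of $(\rho_{j\bar l}(p))$ to the complex tangent space. We denote its eigenvalues and its determinant by
\[
0\le\la=\la_1\le\dots\le\la_n,\qquad J=\la_1\cdots\la_n .
\]

\smallskip
When $p$ is fixed and $\la>0$, H\"ormander \cite{Ho} showed that
\begin{equation}\label{hor}
\lim_{\delta\to0}\delta^{n+2}K(z)=c_nJ,\qquad c_n=\frac{(n+1)!}{4\pi^{n+1}} .
\end{equation}
On smooth strongly pseudoconvex domains, Fefferman \cite{Fe} refined \eqref{hor} to an expansion in powers of $\delta$ with a logarithmic term; see also \cite{BS}. The expansion persists near each strongly pseudoconvex point of a weakly pseudoconvex domain \cite{En}, but its constants are not controlled as $\la\to0$. The problem we solve is to determine, for an arbitrary smooth pseudoconvex domain, how close to the weakly pseudoconvex set these formulas remain valid, and with what error.

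\medskip
The main result is a uniform version of \eqref{hor}.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\C^{n+1}$ be a bounded pseudoconvex domain with $C^4$ boundary. Then for all $z\in\Omega$ near $\pd\Omega$,
\begin{equation}\label{main}
\big|\delta^{n+2}K(z)-c_nJ\big|\le C(\Omega)\,\delta^{1/2}\prod_{j=2}^n(\la_j+\delta^{1/2}).
\end{equation}
Moreover, $\delta^{n+2}K$ extends to a function in $C^{0,1/2}(\overline\Omega)$ with boundary values $c_nJ$.
\end{theorem}

For smooth boundaries, the whole singular part of the expansion is uniform in the parameter $\delta/\la^2$.

\begin{theorem}\label{thm:fef}
Suppose in addition that $\pd\Omega$ is $C^\infty$. There are $c,C>0$, depending only on $\Omega$, and functions $a_1,\dots,a_{n+2}$ on the strongly pseudoconvex part of $\pd\Omega$, with $|a_j|\le C$, such that whenever $\la>0$ and $t=\delta/\la^2\le c$,
\begin{equation}\label{fef}
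\Big|\frac{\delta^{n+2}K(z)}{c_nJ}-1-\sum_{j=1}^{n+1}a_j(p)\,t^j-a_{n+2}(p)\,t^{n+2}\log t\Big|\le Ct^{n+2}.
\end{equation}
\end{theorem}

The exponent $1/2$, the $C^4$ hypothesis, and the region $\delta\le c\la^2$ are all optimal; see Remarks \ref{rem:egg} and \ref{rem:region}. As an application, the limits of Diederich \cite{Di} and Klembeck \cite{Kl} for the Bergman metric and its curvature hold along every sequence with $\delta/\la^2\to0$, whatever the type of the limit point.

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem \ref{thm:main}, and let $\delta\le c(\Omega)\la^2$. Split $X\in\C^{n+1}$ into its complex normal and tangential parts $X_N,X_T$ at $p$. Then
\[
\sum_{j,l}(\log K)_{j\bar l}(z)X_j\bar X_l=(n+2)\Big(\frac{|X_N|^2}{4\delta^2}+\frac{\mathcal L_p(X_T)}{\delta}\Big)\Big(1+O\Big(\frac{\delta^{1/2}}{\la}\Big)\Big).
\]
The holomorphic sectional curvatures of the Bergman metric at $z$ differ from those of the unit ball by $O(\delta^{1/2}/\la)$.
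\end{corollary}

There is a parallel statement for line bundles. Let $(Y,\theta)$ be a compact K\"ahler manifold of dimension $n$, and let $L,E$ be holomorphic line bundles on $Y$ with smooth Hermitian metrics. Write the metric on $L$ locally as $h=e^{-\varphi}$. Now let $\la=\la_1\le\dots\le\la_n$ be the eigenvalues, and $J$ the determinant, of $(\varphi_{j\bar l}(x))$ in coordinates where $\theta(x)=\frac i2\sum dz_j\wedge d\bar z_j$. The Bergman function is
\[
B_k(x)=\sup\Big\{|\sigma(x)|^2:\ \sigma\in H^0(Y,L^k\otimes E),\ \int_Y|\sigma|^2\,\frac{\theta^n}{n!}\le1\Big\}.
\]

\begin{theorem}\label{thm:bundle}
Suppose that $\la\ge0$ on $Y$, and that either $L$ is ample or $E$ is the canonical bundle. Then for all $k\ge1$ and $x\in Y$,
\begin{equation}\label{bundle}
\Big|B_k(x)-\frac{k^n}{\pi^n}J\Big|\le C\,\frac{k^{n-1}}{\la+k^{-1/2}}\prod_{j=2}^n(\la_j+k^{-1/2}).
\end{equation}
In particular, the left side is $O(k^{n-1/2})$ uniformly on $Y$. The constant depends on $h$ only through a bound for the $C^4$ norm of $\log(h/h_0)$, where $h_0$ is a fixed reference metric.
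\end{theorem}

Earlier quantitative work near weakly pseudoconvex points mostly assumes finite type. Catlin \cite{Ca89} determined the size of $K$, up to constant factors, on finite type domains in $\C^2$, and Hsiao-Savale \cite{HS} obtained an expansion at each fixed boundary point of such a domain. Boas-Straube-Yu \cite{BSY} computed nontangential limits at $h$-extendible points, and Ninh \cite{Ni} treated certain tangential sequences converging to such points. Kamimoto \cite{Ka} found an expansion that connects the strongly and weakly pseudoconvex regimes for a class of finite type tube domains in $\C^2$. Without finite type, Ohsawa \cite{Oh} proved a localization principle and growth estimates for $K$. On strongly pseudoconvex domains of finite smoothness, Diederich-Forn{\ae}ss \cite{DF} obtained error terms for the Bergman metric by comparison with balls. To our knowledge, no uniform remainder in \eqref{hor} was known on general smooth pseudoconvex domains.

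\smallskip
For positive line bundles, the asymptotics of $B_k$ are due to Tian \cite{Ti}, Catlin \cite{Ca99} and Zelditch \cite{Ze}. The semipositive case is raised in \cite[Problem 4.8]{MM}. Berman \cite{Be} proved the upper bound for the leading term, without a rate, and Hsiao-Marinescu \cite{HM} proved the expansion on compact subsets of $\{\la>0\}$. Expansions at degenerate points were obtained by Marinescu-Savale \cite{MS} on Riemann surfaces with curvature vanishing to finite order, and by Chiang \cite{Ch} under spectral gap and quasihomogeneity hypotheses. Dinh-Ma-Nguyen \cite{DMN} studied the dependence on a global lower bound $\la\ge\la_*>0$. Their remainder is $k^{n-1}$ times a negative power of $\la_*$ that grows with the dimension. Estimate \eqref{bundle} gives the optimal power $\la_*^{-1}$, and it uses only the value of $\la$ at the point $x$; see Remark \ref{rem:bundle}.

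\smallskip
Our proof rests on Glaeser's inequality $|\nabla u|\le Cu^{1/2}$ for nonnegative $C^2$ functions \cite{Gl}, in the matrix form familiar from degenerate elliptic equations \cite{OR}. Smoothness alone keeps a Levi eigenvalue of size $\la$ from vanishing only within distance $c\la$. Nonnegativity improves this distance to $c\la^{1/2}$, because the cubic terms of the boundary are small wherever the Levi form is small. Related uses of pseudoconvexity to control cubic terms appear in \cite{FH,Fu}. After an anisotropic dilation of a boundary region of depth $c\la^2$, every strongly pseudoconvex point looks the same, with uniform bounds on all derivatives. The kernel localizes to this region with a uniform constant. At greater depth, both terms on the left of \eqref{main} are already as small as the right side.

\smallskip
In the region $\delta\ge c\la^2$ we prove only an upper bound for $K$. Our results therefore do not give the exact order of $K$, or of $B_k$, at a degenerate point. That order depends on higher jets.

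\section{Proof of the uniform estimate}

We prove Theorem \ref{thm:main} and Corollary \ref{cor} together.

\medskip
\textbf{Notation:} we write $a\lesssim b$ if $a\le Cb$, with $C$ independent of $z$ and $p$. In particular, $\la_j\lesssim1$. Points are written $\zeta=(\zeta_0,\zeta')\in\C\times\C^n$, the indices $a,j,l$ run from $1$ to $n$, and
\[
q(\zeta')=\sum_j\la_j|\zeta_j|^2 .
\]
For an open set $G$, $A^2(G)$ is the space of square integrable holomorphic functions, $K_G(\cdot,\cdot)$ is its reproducing kernel, and $K_G(w)=K_G(w,w)$.

\medskip
We begin with the matrix form of Glaeser's inequality.

\begin{lemma}\label{lem:gl}
For $x\in\C^n$ with $|x|\le d$, let $H(x)\ge0$ be Hermitian matrices such that
\[
H(0)=\operatorname{diag}(\la_j),\qquad \la_j\le M,\qquad\|H(x)-H(0)-H'(x)\|\le M|x|^2,
\]
where $H'$ is real linear. Then $|H'_{jl}(x)|\le C(d,M)(\la_j+\la_l)^{1/2}|x|$.
\end{lemma}

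\begin{proof}
Let $\xi$ be a unit vector in the span of $e_j$ and $e_l$, and let $u(x)=\langle H(x)\xi,\xi\rangle$. Moving a distance $\tau\le d$ against the gradient of $u$ gives
\[
0\le u(0)-\tau|\nabla u(0)|+M\tau^2 .
\]
Take $\tau=d\,(u(0)/M)^{1/2}$, or let $\tau\to0$ if $u(0)=0$. Then $|\nabla u(0)|\le Cu(0)^{1/2}\le C(\la_j+\la_l)^{1/2}$. The claim follows by polarization in $\xi$.
\end{proof}

\textbf{Step 1: a normal form.} Choose unitary coordinates centered at $p$ in which the inner normal is the positive $\RE z_0$ axis and $\mathcal L_p$ is diagonal. Then substitute
\[
z_0=\zeta_0+P_2(\zeta')+P_3(\zeta'),\qquad z'=\zeta',
\]
where $P_2,P_3$ are homogeneous holomorphic polynomials of degrees $2$ and $3$. Let $r$ denote $\rho$ in the coordinates $\zeta$. We choose $P_2$, and then $P_3$, so that the Taylor polynomial of degree $3$ of $r(0,\zeta')$ has no holomorphic or antiholomorphic terms. The coefficients of $P_2,P_3$ are bounded uniformly in $p$, so $r$ is uniformly bounded in $C^4$ on a fixed ball $|\zeta|\le d$.

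The substitution is an automorphism of $\C^{n+1}$ with Jacobian one, so it preserves $K$. Along $\zeta'=0$ it is the identity to first order. Our point $z$ is $(\delta,0)$, and
\begin{equation}\label{nf}
r=-\RE\zeta_0+q(\zeta')+R(\zeta),\qquad R(0)=0,\quad\nabla R(0)=0,
\end{equation}
\[
R(0,\zeta')=\RE\sum r_{aj\bar l}(0)\,\zeta_a\zeta_j\bar\zeta_l+O(|\zeta'|^4).
\]

In the frame $\pd_j-(r_j/r_0)\pd_0$, where $r_0=\pd r/\pd\zeta_0$, the Levi form has the $C^2$ matrix
\[
H_{jl}=r_{j\bar l}-\frac{r_{0\bar l}\,r_j}{r_0}-\frac{r_{j\bar0}\,r_{\bar l}}{r_{\bar0}}+\frac{r_{0\bar0}\,r_jr_{\bar l}}{|r_0|^2}.
\]
It is nonnegative at the boundary points $(x(\zeta'),\zeta')$, where $x(\zeta')=O(|\zeta'|^2)$ is the real solution of $r(x,\zeta')=0$. Lemma \ref{lem:gl} gives $|\pd_aH_{jl}(0)|\lesssim(\la_j+\la_l)^{1/2}$. On the other hand, $r_j(0)=r_{aj}(0)=0$ and $r_0(0)=-1/2$, so
\[
\pd_aH_{jl}(0)=r_{aj\bar l}(0)+2r_{j\bar0}(0)\,r_{a\bar l}(0).
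\]
Since $|r_{a\bar l}(0)|\le\la_l\lesssim\la_l^{1/2}$, we conclude that
\begin{equation}\label{cubic}
|r_{aj\bar l}(0)|\lesssim(\la_j+\la_l)^{1/2}.
\end{equation}
Together with $|R(\zeta)-R(0,\zeta')|\lesssim|\zeta_0||\zeta|$, this gives
\begin{equation}\label{R}
|R(\zeta)|\lesssim|\zeta_0||\zeta|+q(\zeta')^{1/2}|\zeta'|^2+|\zeta'|^4 .
\end{equation}

\medskip
\textbf{Step 2: an upper bound.} Consider the polydisc
\[
P=\Big\{|\zeta_0-\delta|<\frac\delta2,\quad|\zeta_j|^2<\frac{c_1\delta}{\la_j+\delta^{1/2}}\Big\}.
\]
On $P$ we have $q\le nc_1\delta$ and $|\zeta'|^2\le nc_1\delta^{1/2}$. By \eqref{nf} and \eqref{R}, $r\le-\delta/2+Cc_1\delta+C\delta^{5/4}$ there. Hence $P\subset\Omega$ if $c_1$ and $\delta$ are small. The mean value inequality gives $|K_\Omega(\zeta,\tilde\zeta)|\lesssim|P|^{-1}$ for $\zeta,\tilde\zeta$ in the concentric polydisc of half the size. All radii of $P$ are $\gtrsim\delta$, so Cauchy's estimates yield
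\begin{equation}\label{upper}
K(z)+\delta|\nabla K(z)|\lesssim\delta^{-n-2}\prod_{j=1}^n(\la_j+\delta^{1/2}).
\end{equation}

\medskip
\textbf{Step 3: rescaling at depth $\la^2$.} Assume $\la>0$. For a small constant $\kappa>0$, put
\[
\eps=\kappa^2\la^2,\qquad w_0=\zeta_0/\eps,\qquad w_j=(\la_j/\eps)^{1/2}\zeta_j,\qquad\langle w\rangle=|w_0|+|w'|^2 .
\]
Let $D$ be the image of $\Omega$, and let $D'=D\cap\{|w|<4\}$. Our point becomes $(s,0)$ with $s=\delta/\eps$, and
\begin{equation}\label{jac}
K(z)=\eps^{-n-2}J\,K_D\big((s,0)\big).
\end{equation}
We have $q=\eps|w'|^2$ and $|\zeta'|\le\kappa\la^{1/2}|w'|$. Thus on $|w|\le4$ the domain $D$ has the defining function
\[
\tilde r=r/\eps=-\RE w_0+|w'|^2+\tilde R(w),
\]
and \eqref{R} shows that
\begin{equation}\label{Rt}
|\tilde R(w)|\lesssim\kappa\langle w\rangle^{3/2}.
\end{equation}

We also claim that
\begin{equation}\label{C4}
\|\tilde R\|_{C^4(|w|\le4)}\lesssim\kappa,
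\end{equation}
and that all $C^m$ norms of $\tilde R$ are bounded uniformly in $p$ if $\pd\Omega$ is $C^\infty$. Each derivative in $w_0$ or $\bar w_0$ produces a factor $\eps$, and each derivative in $w'$ or $\bar w'$ produces a factor at most $\kappa\la^{1/2}$. So a derivative of $\tilde R=R/\eps$ is $O(\kappa)$ if it has order at least four, or if it has order at least two and involves $w_0$ or $\bar w_0$. The remaining derivatives vanish at the origin, except for the mixed third derivatives in $w'$. By \eqref{cubic}, these are bounded at the origin by a constant times
\[
\eps^{1/2}\Big(\frac{\la_j+\la_l}{\la_a\la_j\la_l}\Big)^{1/2}\lesssim\frac{\eps^{1/2}}{\la}=\kappa .
\]
Taylor's formula proves the claim.

Now fix $\kappa$ so small that $|\tilde R|\le\langle w\rangle/10$ for $|w|\le4$. Constants may depend on $\kappa$ from here on. On $D\cap\{|w|\le4\}$ we have $\RE w_0>\frac9{10}|w'|^2-\frac1{10}|w_0|$, and therefore
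\begin{equation}\label{sector}
w_0\ne0,\qquad|\arg w_0|\le\frac{2\pi}3,\qquad|w'|^2\le\frac{11}9|w_0| .
\end{equation}

\medskip
\textbf{Step 4: localization.} We use H\"ormander's theorem \cite{Ho} in the following form; see \cite{De,Bl}. Let $W$ be a bounded $C^2$ plurisubharmonic function on a bounded pseudoconvex domain. Let $\alpha$ be a $\db$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le\Gamma\,i\pd\db W$ for an integrable function $\Gamma\ge0$. Then $\db u=\alpha$ has a solution with $\int|u|^2e^{-W}\le\int\Gamma e^{-W}$.

\begin{lemma}\label{lem:loc}
Let $G$ be open, with $D\cap\{|w|<2\}\subset G\subset D'$. For every $f\in A^2(G)$ there is $F\in A^2(D)$ such that
\[
\int_G|F-f|^2+\int_{D\setminus G}|F|^2\lesssim\int_{G\cap\{|w_0|\ge1/16\}}|f|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{sector}, the function $g=\RE\sqrt{w_0}$ is pluriharmonic on $D'$, and $\frac12|w_0|^{1/2}\le g\le|w_0|^{1/2}$. On $D\cap\{|w|=4\}$ we have $|w_0|>3$, so $g>3/4$ there. Hence
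\[
W=(3/4-g)_+^3\ \text{ in }D',\qquad W=0\ \text{ in }D\setminus D'
\]
is a bounded $C^2$ plurisubharmonic function on $D$. Where $g\le1/2$, it satisfies $i\pd\db W\ge\frac32\,i\pd g\wedge\db g$. Also, $D'\cap\{g\le1/2\}\subset\{|w|<2\}$ by \eqref{sector}.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Then $\chi(g)f$ extends by zero to a smooth function on $D$. The form $\alpha=\db(\chi(g)f)=\chi'(g)f\,\db g$ satisfies the hypothesis above with $\Gamma=C|f|^2$ on $D'\cap\{1/4\le g\le1/2\}$, and $\Gamma=0$ elsewhere. Let $u$ be the resulting solution, and put $F=\chi(g)f-u$. Since $g\ge1/4$ implies $|w_0|\ge1/16$, both $u$ and $(1-\chi(g))f$ obey the required bound.
\end{proof}

\textbf{Step 5: comparison with the ball.} Assume that $s\le s_0$, a small constant. We use the Cayley transform centered at $(s,0)$:
\[
b_0=\frac{s-w_0}{s+w_0},\qquad b'=\frac{2s^{1/2}w'}{s+w_0},\qquad 1-|b|^2=\frac{4s(\RE w_0-|w'|^2)}{|s+w_0|^2}.
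\]
It maps $\{w_0\ne-s\}$ biholomorphically onto $\{b_0\ne-1\}$. We claim that for a large constant $C_1$,
\begin{equation}\label{squeeze}
\mathbb B_-\subset b(D')\subset\mathbb B_+,\qquad\text{where }\mathbb B_\pm=\{|b|^2<1\pm C_1s^{1/2}\}.
\end{equation}
On $D'$, \eqref{sector} gives $|s+w_0|\gtrsim s+\langle w\rangle$. So by \eqref{Rt},
\[
|b|^2-1\lesssim\frac{s\langle w\rangle^{3/2}}{(s+\langle w\rangle)^2}\le s^{1/2},
\]
which is the second inclusion. Conversely, if $b\in\mathbb B_-$, then
\[
\RE w_0-|w'|^2>\frac{C_1|s+w_0|^2}{4s^{1/2}}\ge\frac{C_1(s^2+|w_0|^2)}{4s^{1/2}}\ge\frac{C_1}4|w_0|^{3/2}.
\]
It follows that $|w'|^2<|w_0|<4s^{1/2}/C_1\le1$. Hence $|w|<2$ and $\langle w\rangle\le2|w_0|$. By \eqref{Rt}, $\tilde r(w)<0$ if $C_1$ is large. This proves \eqref{squeeze}.

For $F\in A^2(D)$, let $\hat F=F\det(\pd w/\pd b)$, regarded as a function on $\mathbb B_-$. Let $\hat K$ be the kernel $K_D$ transformed in the same way. The map $F\mapsto\hat F$ is a contraction into $A^2(\mathbb B_-)$, so $K_{\mathbb B_-}-\hat K$ is a positive semidefinite kernel.

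For a lower bound, fix $b^*$ with $|b^*|\le1/2$. The function $K_{\mathbb B_+}(\cdot,b^*)$ is uniformly bounded on $\mathbb B_+$. Put
\[
f=K_{\mathbb B_+}(b(w),b^*)\det(\pd b/\pd w)\quad\text{on }D'.
\]
Then $\|f\|^2_{L^2(D')}\le K_{\mathbb B_+}(b^*)$, and $|f|^2\lesssim s^{n+2}$ where $|w_0|\ge1/16$. Apply Lemma \ref{lem:loc} with $G=D'$, and use the mean value inequality in $\mathbb B_-$. We obtain $F\in A^2(D)$ with
\[
\|F\|_{L^2(D)}\le K_{\mathbb B_+}(b^*)^{1/2}+Cs^{(n+2)/2},\qquad|\hat F(b^*)-K_{\mathbb B_+}(b^*)|\lesssim s^{(n+2)/2}.
\]
Therefore $\hat K(b^*)\ge K_{\mathbb B_+}(b^*)-Cs^{(n+2)/2}$.

Let $\mathbb B$ be the unit ball. For $|b|,|\tilde b|\le1/2$ we have $K_{\mathbb B_\pm}(b,\tilde b)=K_{\mathbb B}(b,\tilde b)+O(s^{1/2})$. So the semidefinite kernel $K_{\mathbb B_-}-\hat K$ is $O(s^{1/2})$ on the diagonal of this set, and hence off the diagonal too. Cauchy's estimates now give, for each $m\ge0$,
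\begin{equation}\label{close}
\Big|\nabla_b^m\Big(\frac{\hat K(b)}{K_{\mathbb B}(b)}-1\Big)\Big|\le C_m\frac{\delta^{1/2}}\la\qquad\text{at }b=0.
\end{equation}

\medskip
\textbf{Step 6: conclusion.} In terms of $\zeta$, we have $b_0=(\delta-\zeta_0)/(\delta+\zeta_0)$ and $b_j=2(\delta\la_j)^{1/2}\zeta_j/(\delta+\zeta_0)$. Since $K_{\mathbb B}(b)=4c_n(1-|b|^2)^{-n-2}$, near $(\delta,0)$ we get
\begin{equation}\label{ratio}
(-r)^{n+2}K=c_nJ\Big(\frac{-r}{\RE\zeta_0-q}\Big)^{n+2}\frac{\hat K(b)}{K_{\mathbb B}(b)}.
\end{equation}
Here $J$ is the fixed number attached to $p$. At $(\delta,0)$ the quotient in parentheses equals $1$. Its gradient vanishes there, because $\nabla\rho$ is constant along the normal. Also $|\pd b/\pd\zeta|\lesssim\delta^{-1}$ at this point. Write $U=(-\rho)^{n+2}K$. If $\delta\le s_0\kappa^2\la^2$, then \eqref{close} and \eqref{ratio} give
\begin{equation}\label{final}
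|U(z)-c_nJ|+\delta|\nabla U(z)|\lesssim\delta^{1/2}\prod_{j=2}^n(\la_j+\delta^{1/2}).
\end{equation}
Otherwise $\la\lesssim\delta^{1/2}$, and \eqref{final} follows from \eqref{upper}. This proves \eqref{main}, and shows that $|\nabla U|\lesssim\delta^{-1/2}$ near $\pd\Omega$. By the Hardy-Littlewood lemma, $U\in C^{0,1/2}(\overline\Omega)$.

Finally, in the coordinates $b$ the Bergman metric of $\Omega$ has the potential $\log\hat K$. By \eqref{close}, its $2$-jet at $0$ differs from that of the Bergman metric of $\mathbb B$ by $O(\delta^{1/2}/\la)$. The latter metric equals $(n+2)|db|^2$ at $0$, where $db_0=-d\zeta_0/(2\delta)$ and $db_j=(\la_j/\delta)^{1/2}d\zeta_j$. Corollary \ref{cor} follows. \qed

\begin{remark}\label{rem:egg}
For $3<\beta\le4$, consider the convex domain
\[
\Omega_\beta=\{|z_0|^2+|z_1|^\beta+|z_2|^2+\dots+|z_n|^2<1\}.
\]
Its slice over $z_0$ has volume proportional to $(1-|z_0|^2)^{n-1+2/\beta}$. Expanding in monomials gives
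\[
K(z_0,0)=c\,(1-|z_0|^2)^{-n-1-2/\beta}.
\]
So $\delta^{n+2}K$ is comparable to $\delta^{1-2/\beta}$ along the normal at $(1,0)$, where $J=0$. The case $\beta=4$ shows that the exponent $1/2$ in Theorem \ref{thm:main} is optimal, even for real analytic boundaries. The case $\beta<4$ shows that $C^4$ cannot be replaced by $C^{3,\alpha}$ with $\alpha<1$.
\end{remark}

\section{Proof of the uniform expansion}

We prove Theorem \ref{thm:fef}. We use the theorems of Fefferman \cite{Fe} and Kerzman \cite{Ke}, together with their stability under $C^\infty$ perturbations, due to Greene-Krantz \cite{GK}. Suppose that $r_G$ ranges over a $C^\infty$-compact family of defining functions of bounded strongly pseudoconvex domains $G\subset\C^{n+1}$. Then
\begin{equation}\label{GK}
K_G=A_G\,(-r_G)^{-n-2}+A'_G\log(-r_G),
\end{equation}
where $A_G,A'_G$ are uniformly bounded in $C^m(\overline G)$ for every $m$. Moreover, for each $\tau>0$, the kernel $K_G(w,\tilde w)$ is uniformly bounded on $|w-\tilde w|\ge\tau$.

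\medskip
Fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,4]$, $\psi'>0$ on $(4,\infty)$, and $\psi(9)\ge4$. The convex function
\[
-\RE w_0+|w'|^2+\psi(|w|^2)
\]
takes negative values, and it is positive for $|w|\ge3$. So it defines a smoothly bounded domain. This domain is strongly pseudoconvex: its boundary is a piece of the standard quadric where $|w|\le2$, and the defining function is strictly plurisubharmonic where $|w|>2$.

With the notation of Step 3, put
\[
r_G=\tilde r+\psi(|w|^2),\qquad G=\{|w|<4:\ r_G<0\}.
\]
By \eqref{C4}, $r_G$ is within $C\kappa$ of the convex function above in $C^2$, and each of its $C^m$ norms is bounded independently of $p$. Take $\kappa$ small enough. By the Arzel\`a-Ascoli theorem, the functions $r_G$, as $p$ varies, lie in a $C^\infty$-compact family of the required kind. Also $D\cap\{|w|<2\}\subset G\subset D'$.

Let $s\le1/32$ and $w^*=(s,0)$. Apply Lemma \ref{lem:loc} to $f=K_G(\cdot,w^*)$. This function is uniformly bounded on $G\cap\{|w_0|\ge1/16\}$, so the right side in the lemma is $O(1)$. The reproducing property gives $F(w^*)=\int_GF\bar f$. Therefore
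\begin{align*}
K_G(w^*)\ge K_D(w^*)&\ge2\RE F(w^*)-\int_D|F|^2\\
&=K_G(w^*)-\int_G|F-f|^2-\int_{D\setminus G}|F|^2\ \ge\ K_G(w^*)-C.
\end{align*}
Since $\rho$ is the signed distance, $r_G(w^*)=-s$. Expanding $A_G(s,0)$ and $A'_G(s,0)$ in \eqref{GK} by Taylor's formula, we find
\[
K_D(w^*)=\sum_{j=0}^{n+1}A_j\,s^{j-n-2}+A_{n+2}\log s+O(1).
\]
The coefficients $A_j$ depend only on $p$ and are uniformly bounded. By \eqref{jac}, $\delta^{n+2}K(z)/J=s^{n+2}K_D(w^*)$. Theorem \ref{thm:main} shows that $A_0=c_n$. Substituting $s=t/\kappa^2$ gives \eqref{fef}. \qed

\begin{remark}\label{rem:region}
The region $\delta\le c\la^2$ cannot be enlarged in order of magnitude. In $\Omega_4$, let $p=(p_0,p_1,0,\dots,0)$ with $p_1\ne0$ small. Then $\la$ and $J$ are comparable to $|p_1|^2$. For $z$ on the normal at $p$ with $\delta\ge|p_1|^4$, we have $1-|z_0|^2\le3\delta$. The monomial expansion of $K$ has nonnegative terms, so $K(z)\ge K(z_0,0)\gtrsim\delta^{-n-3/2}$. Hence
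\[
\frac{\delta^{n+2}K(z)}{J}\gtrsim\frac{\delta^{1/2}}\la,
\]
and the left side tends to infinity when $\delta/\la^2$ does.
\end{remark}

\section{Proof of the estimate for line bundles}

We prove Theorem \ref{thm:bundle}. Implied constants are now independent of $x$ and $k$.

Choose coordinates $|z|\le d$ centered at $x$, with uniform bounds, in which $\theta(x)$ is Euclidean and $(\varphi_{j\bar l}(0))$ is diagonal. Choose a frame of $L$ in which $\varphi$ has no holomorphic or antiholomorphic Taylor terms of degree at most $3$. Choose a frame of $E$ of unit length at $x$. A section $\sigma$ is then represented by a function $f$, and
\[
|\sigma(x)|=|f(0)|,\qquad|\sigma|^2\,\frac{\theta^n}{n!}=|f|^2e^{-k\varphi}v\,dV .
\]
Here $dV$ is Lebesgue measure, $v(0)=1$, and $\log v$ is bounded in $C^2$. Lemma \ref{lem:gl}, applied to $H=(\varphi_{j\bar l})$, gives
\begin{equation}\label{phi}
\varphi=q+T+O(|z|^4),\qquad|T|\lesssim q^{1/2}|z|^2,
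\end{equation}
where $T$ is a homogeneous cubic. It also gives, for $\xi\in\C^n$,
\begin{equation}\label{hess}
\Big|\sum\varphi_{j\bar l}(z)\xi_j\bar\xi_l-q(\xi)\Big|\lesssim|z|\,q(\xi)^{1/2}|\xi|+|z|^2|\xi|^2 .
\end{equation}
Put $N=k\la^2$.

\medskip
\textbf{The upper bound.} We refine the submean argument of \cite{Be}. Let $\eta\ge0$ be such that $\Lambda=k(\la+\eta)\ge1$. Let $\mu$ be the probability measure on $|z|<d$ with density
\[
\gamma=Z^{-1}e^{-k(q+\eta|z|^2)} .
\]
Elementary Gaussian estimates give
\[
-\log Z\le\log\Big(\frac{k^n}{\pi^n}\prod_j(\la_j+\eta)\Big)+\frac C\Lambda,\qquad\int|z|^2d\mu\lesssim\frac1\Lambda,\qquad\int|z|^4d\mu\lesssim\frac1{\Lambda^2}.
\]
The measure $\mu$ is invariant under $z\mapsto e^{i\tau}z$. So subharmonicity on complex lines and Jensen's inequality yield
\[
\log|f(0)|^2\le\int\log|f|^2\,d\mu\le\log\|\sigma\|^2+\int(k\varphi-\log v+\log\gamma)\,d\mu .
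\]
The cubic $T$ and the linear part of $\log v$ are odd, so their integrals vanish. By \eqref{phi},
\[
B_k(x)\le\frac{k^n}{\pi^n}\prod_j(\la_j+\eta)\,\exp\Big(\frac{Ck}{\Lambda^2}+\frac C\Lambda\Big).
\]
The choice $\eta=k^{-1/2}$ gives $B_k(x)\lesssim k^n\prod_j(\la_j+k^{-1/2})$. This proves \eqref{bundle} when $N\le N_0$, for any fixed $N_0$.

Now suppose that $N\ge N_0$, with $N_0$ large. Then $k\la\gtrsim N$, and the choice $\eta=0$ gives
\[
B_k(x)\le\frac{k^n}{\pi^n}J\Big(1+\frac CN\Big).
\]
It remains to prove the matching lower bound.

\medskip
\textbf{The lower bound.} We follow the peak section method of \cite{Ti}. Let $\eps=\kappa^2\la^2$. On $\{q\le\eps\}$ we have $|z|^2\le q/\la\le\kappa^2\la$. By \eqref{phi} and \eqref{hess}, we can fix $\kappa$ so that on this set
\begin{equation}\label{good}
|\varphi-q|\le C\frac{q^{3/2}}\la\le\frac q2,\qquad\sum\varphi_{j\bar l}\,\xi_j\bar\xi_l\ge\frac12q(\xi).
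\end{equation}
Let $\chi=\chi_0(q/\eps)$, where $0\le\chi_0\le1$ is a fixed cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We regard $\chi$ as a smooth section of $L^k\otimes E$. Let $v_1$ be the linear part of $v$. On $\{q\le\eps\}$,
\[
k^2(\varphi-q)^2+k|z|^4+|z|^2\lesssim N^{-1}(1+kq)^3 .
\]
Expanding the exponential and using \eqref{good}, we get
\[
e^{-k\varphi}v=e^{-kq}(1-kT+v_1)+O\big(N^{-1}(1+kq)^3e^{-kq/2}\big).
\]
Since $\chi$ is even, the terms $T$ and $v_1$ do not contribute to its norm. Thus
\begin{equation}\label{chi}
\|\chi\|^2\le\frac{\pi^n}{k^nJ}\Big(1+\frac CN\Big).
\end{equation}

Let $\mathcal K_Y$ be the canonical bundle. Under either hypothesis of the theorem, there is a fixed $m\ge0$ such that $L^m\otimes E\otimes\mathcal K_Y^{-1}$ has a smooth semipositive metric $h'$. We have $k\ge2m$ if $N_0$ is large. Regard sections of $L^k\otimes E$ as $(n,0)$-forms with values in $L^k\otimes E\otimes\mathcal K_Y^{-1}$, and give this bundle the metric $h^{k-m}\otimes h'$. Its curvature $\Theta$ satisfies $\Theta\ge\frac k2\,i\pd\db\varphi\ge0$. The resulting $L^2$ norm is equivalent to the original one, uniformly in $k$.

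For a semipositive line bundle on a compact K\"ahler manifold, Demailly's theorem \cite{De} solves $\db u=\alpha$ for any closed $(n,1)$-form $\alpha$ with $\int|\alpha|_\Theta^2<\infty$, with the bound $\|u\|^2\le\int|\alpha|^2_\Theta$. Take $\alpha=\db\chi$, which is supported in $\{\eps/2\le q\le\eps\}$. By \eqref{good}, the scalar form $\db\chi$ has squared $\Theta$-length at most $C/(k\eps)$, and $k\eps=\kappa^2N$. Hence
\[
\|u\|^2\lesssim\int_{\{q\ge\eps/2\}}e^{-kq/2}\,dV\lesssim\frac{e^{-cN}}{k^nJ}.
\]
If $N_0$ is large, $u$ is holomorphic on the ellipsoid $\{q<1/k\}$, where $k\varphi\le3/2$. The mean value inequality gives $|u(0)|^2\lesssim k^nJ\|u\|^2\lesssim e^{-cN}$. Testing $B_k$ with the holomorphic section $\chi-u$ and using \eqref{chi}, we obtain
\[
B_k(x)\ge\frac{k^n}{\pi^n}J\Big(1-\frac CN\Big).
\]
Since $k^nJ/N=k^{n-1}\la^{-1}\prod_{j\ge2}\la_j$ and $\la\gtrsim k^{-1/2}$, this completes the proof of \eqref{bundle}. \qed

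\begin{remark}\label{rem:bundle}
Estimate \eqref{bundle} is sharp. Let $Y=\mathbb P^1$ with the Fubini-Study form, let $E$ be trivial, and give $L=\mathcal O(1)$ the smooth semipositive weights
\[
\varphi_\tau=\frac{1-\tau}2\log(1+|z|^4)+\tau\log(1+|z|^2),\qquad0\le\tau\le\frac12 .
\]
By rotational symmetry, $B_k(0)^{-1}=\int e^{-k\varphi_\tau}\theta\lesssim k^{-1/2}$. On the other hand, both $\la(0)$ and $\min_Y\la$ are comparable to $\tau$.

For $\tau=0$, this shows that the uniform remainder $k^{1/2}$ is attained. For $\tau$ equal to a small multiple of $k^{-1/2}$, the remainder at $0$ is $\gtrsim\tau^{-1}$. So the power $\la_*^{-1}$ cannot be improved, even for metrics bounded in $C^\infty$. Products with $\mathbb P^{n-1}$ give the same conclusions in every dimension.
\end{remark}

\begin{thebibliography}{DMN}

\bibitem[Be]{Be} R. Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. 248 (2004).

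\bibitem[Bl]{Bl} Z. B{\l}ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[BSY]{BSY} H. Boas, E. Straube, and J. Yu, \emph{Boundary limits of the Bergman kernel and metric}, Michigan Math. J. 42 (1995).

\bibitem[BS]{BS} L. Boutet de Monvel and J. Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976).

\bibitem[Ca1]{Ca89} D. Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. 200 (1989).

\bibitem[Ca2]{Ca99} D. Catlin, \emph{The Bergman kernel and a theorem of Tian}, in Analysis and Geometry in Several Complex Variables (Katata, 1997), Birkh\"auser, 1999.

\bibitem[Ch]{Ch} Y.-L. Chiang, \emph{Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points}, arXiv:2609.24869.

\bibitem[De]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

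\bibitem[Di]{Di} K. Diederich, \emph{Das Randverhalten der Bergmanschen Kernfunktion und Metrik in streng pseudo-konvexen Gebieten}, Math. Ann. 187 (1970).

\bibitem[DF]{DF} K. Diederich and J. E. Forn{\ae}ss, \emph{Boundary behavior of the Bergman metric}, preprint, 2015.

\bibitem[DMN]{DMN} T.-C. Dinh, X. Ma, and V.-A. Nguyen, \emph{On the asymptotic behavior of Bergman kernels for positive line bundles}, Pacific J. Math. 289 (2017).

\bibitem[En]{En} M. Engli\v{s}, \emph{Pseudolocal estimates for $\db$ on general pseudoconvex domains}, Indiana Univ. Math. J. 50 (2001).

\bibitem[Fe]{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974).

\bibitem[FH]{FH} J. E. Forn{\ae}ss and A.-K. Herbig, \emph{A note on plurisubharmonic defining functions in $\C^n$}, Math. Ann. 342 (2008).

\bibitem[Fu]{Fu} S. Fu, \emph{The Kobayashi metric in the normal direction and the mapping problem}, arXiv:0810.1063.

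\bibitem[Gl]{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).

\bibitem[GK]{GK} R. Greene and S. Krantz, \emph{Deformation of complex structures, estimates for the $\db$ equation, and stability of the Bergman kernel}, Adv. Math. 43 (1982).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965).

\bibitem[HM]{HM} C.-Y. Hsiao and G. Marinescu, \emph{Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles}, Comm. Anal. Geom. 22 (2014).

\bibitem[HS]{HS} C.-Y. Hsiao and N. Savale, \emph{Bergman-Szeg\H{o} kernel asymptotics in weakly pseudoconvex finite type cases}, arXiv:2009.07159.

\bibitem[Ka]{Ka} J. Kamimoto, \emph{Asymptotic expansion of the Bergman kernel for weakly pseudoconvex tube domains in $\C^2$}, Ann. Fac. Sci. Toulouse Math. 7 (1998).

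\bibitem[Ke]{Ke} N. Kerzman, \emph{The Bergman kernel function. Differentiability at the boundary}, Math. Ann. 195 (1972).

\bibitem[Kl]{Kl} P. Klembeck, \emph{K\"ahler metrics of negative curvature, the Bergmann metric near the boundary, and the Kobayashi metric on smooth bounded strictly pseudoconvex sets}, Indiana Univ. Math. J. 27 (1978).

\bibitem[MM]{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.

\bibitem[MS]{MS} G. Marinescu and N. Savale, \emph{Bochner Laplacian and Bergman kernel expansion of semi-positive line bundles on a Riemann surface}, arXiv:1811.00992.

\bibitem[Ni]{Ni} Ninh Van Thu, \emph{Asymptotic behavior of the Bergman kernel and associated invariants in weakly pseudoconvex domains}, arXiv:2509.00301.

\bibitem[Oh]{Oh} T. Ohsawa, \emph{Boundary behavior of the Bergman kernel function on pseudoconvex domains}, Publ. Res. Inst. Math. Sci. 20 (1984).

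\bibitem[OR]{OR} O. A. Oleinik and E. V. Radkevich, \emph{Second Order Equations with Nonnegative Characteristic Form}, Plenum Press, 1973.

\bibitem[Ti]{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\bibitem[Ze]{Ze} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998), no. 6.

\end{thebibliography}

\end{document}
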